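\documentclass[11pt,a4paper]{scrartcl}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage[margin=2.7cm]{geometry}
\usepackage[hidelinks]{hyperref}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\CP}{\mathbb{CP}}
\newcommand{\Gt}{\mathrm{G}_2}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\err}{\mathfrak{e}}
\newcommand{\vol}{\mathrm{vol}}
\newcommand{\Fix}{\mathrm{Fix}}
\newcommand{\cin}{\chi_{\mathrm{in}}}
\newcommand{\cout}{\chi_{\mathrm{out}}}
\numberwithin{equation}{section}
\newtheorem{introtheorem}{Theorem}
\renewcommand{\theintrotheorem}{\Alph{introtheorem}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

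\title{A compact space with holonomy $\Gt$ and chiral isolated singularities}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We construct a compact space with holonomy $\Gt$ that is smooth away from eight points. Each of these points is chiral in the sense of Witten: the cube of a global degree two cohomology class is non-zero on its link. For this we extend the Joyce--Karigiannis resolution of $\Gt$-orbifolds to harmonic 1-forms with isolated zeros of order three. The gluing problem is obstructed at the zeros. Following an idea of Gutwein, we work equivariantly with respect to orientation-reversing symmetries that preserve the coassociative 4-form, which removes the obstructions that cannot be absorbed into parameters. The links of the singular points have the homology of $\CP^3$, while the metric tangent cones are $\R^3\times(\R^4/\pm1)$. In particular, an isolated singularity of a metric with holonomy $\Gt$ need not be modelled on a cone with smooth cross-section.
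\end{abstract}

\section{Introduction}

By a \emph{compact $\Gt$-space with isolated singularities} we mean a compact metric space $N=N^\circ\cup Z$ with the following properties. The set $Z$ is finite, $N^\circ$ is a 7-manifold with a torsion-free $\Gt$-structure whose metric completion is $N$, and each $p\in Z$ has a neighbourhood homeomorphic to the cone over a closed 6-manifold $Y_p$. We call $p$ \emph{chiral} if
\[ \int_{Y_p}\varpi^3\neq0\qquad\text{for some }\varpi\in H^2(N^\circ;\Z). \]
The name comes from M-theory. Smooth $\Gt$-manifolds give rise to no charged chiral fermions, whereas Witten \cite{Wit} argued that this integral is a local anomaly which forces such fermions to be present at $p$. Non-compact models are studied in \cite{AtW,AcW}. For instance, the vertex of the Bryant--Salamon cone over $\CP^3$ is chiral, and the vertex of the cone over $S^3\times S^3$ is not. These papers, which date from 2001, raise the question whether chiral points occur on a \emph{compact} space with holonomy $\Gt$. We show that they do.

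\textbf{The Joyce--Karigiannis construction:} Let $\iota$ be an involution of a compact $\Gt$-manifold $(M,\phi_0)$ with fixed locus $L$. Joyce and Karigiannis \cite{JK} resolve $M/\iota$ by gluing in a family of Eguchi--Hanson spaces along the 3-manifold $L$. The family is determined by a harmonic 1-form $\lambda$ on $L$, and the exceptional sphere over $x\in L$ has diameter comparable to $t|\lambda(x)|^{1/2}$ for a small parameter $t$. They require $\lambda$ to have no zeros. Isolated zeros are expected to produce singular points \cite[Section~8]{JK} which carry chiral matter \cite{PW}. At distance $\rho$ from a non-degenerate zero, however, the spheres have size $t\rho^{1/2}$. This exceeds $\rho$ close to the zero, and the approximation underlying the construction breaks down. At a zero of order three the size is $t\rho^{3/2}$, so the approximation improves as one approaches the zero. We use zeros of this kind.

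\textbf{Summary of results:} The correction to the approximate solution must now decay at the zeros quickly enough not to destroy the shrinking spheres. This leads to obstructions. Gutwein \cite{Gut} overcame obstructions in a gluing problem for $\Gt$-instantons by means of an involution which reverses the orientation and preserves $\psi_0=*\phi_0$. We apply this idea to the $\Gt$-structure itself. An isometry with derivative $-1$ at a zero forces all invariant 4-forms to be even around that point, and thereby removes every obstruction of the opposite parity.

\begin{introtheorem}[Theorem~\ref{thm:perturb} and Propositions~\ref{prop:preglue}, \ref{prop:shape} and~\ref{prop:linear}]\label{thm:A}
Let $(M,\phi_0,\iota,G,\lambda)$ be gluing data as in Definition~\ref{def:data}, and let $Z$ be the zero set of $\lambda$. For all small $t>0$, gluing Eguchi--Hanson spaces into $M/\iota$ along $L\setminus Z$ yields a compact $\Gt$-space $N=N^\circ\cup Z$ with isolated singularities. There is a class $\varpi\in H^2(N^\circ;\Z)$ such that for every $p\in Z$:
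\begin{enumerate}
\item $Y_p$ is simply connected and has the integral homology of $\CP^3$;
\item $\int_{Y_p}\varpi^3=\pm\operatorname{ind}_p\lambda$ and $p_1(Y_p)=4\varpi^2|_{Y_p}$;
\item the tangent cone of $N$ at $p$ is $\R^3\times(\R^4/\pm1)$.
\end{enumerate}
If $N^\circ$ is simply connected, then its holonomy group is $\Gt$.
\end{introtheorem}

Gluing data require control over all zeros of a harmonic 1-form for a metric that is not explicit. We produce such data from a real K3 surface and obtain the following.

\begin{introtheorem}[Proposition~\ref{prop:example}]\label{thm:B}
There is a compact $\Gt$-space $N$ with exactly eight singular points whose smooth part is simply connected and has holonomy $\Gt$. All eight points are chiral: a class $\varpi\in H^2(N^\circ;\Z)$ satisfies $\int_{Y_p}\varpi^3=\pm3$ at each of them.
\end{introtheorem}

By Stokes' theorem, each sign occurs four times.

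\textbf{Comparison to previous constructions:} We know of no earlier compact example with a chiral point. The construction of \cite{JK} was extended by Majewski \cite{Maj2}, using the uniform elliptic theory of \cite{Maj1}, and Chiu, Platt and Spicer \cite{CPS} found new nowhere vanishing harmonic 1-forms to which it applies. Langlais and Majewski \cite{LM} constructed non-compact Calabi--Yau models for the case in which $\lambda$ vanishes along circles. Isolated singularities of $\Gt$-structures with torsion are studied in \cite{SS}.

Our singularities are $\Gt$-analogues of the Calabi--Yau singularities with singular tangent cone found by Hein--Naber and Sz\'ekelyhidi \cite{Sze}. They are cones over smooth manifolds topologically, but not metrically. We do not treat non-degenerate zeros of $\lambda$, at which the Bryant--Salamon cone over $\CP^3$ is expected to appear.

The approximate solution uses Kronheimer's family of ALE spaces \cite{Kro} with its natural connection, as in \cite{LM}; compare also Donaldson's adiabatic equations \cite{Don}. The non-linear argument follows Joyce \cite[Sections~10.3 and~11.6]{Joy}.

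\textbf{Outline of the paper:} Section~\ref{sec:background} collects facts about $\Gt$-structures and Eguchi--Hanson spaces. Section~\ref{sec:perturb} proves an abstract perturbation theorem. Section~\ref{sec:approx} constructs the approximate solutions to which it is applied, and Section~\ref{sec:linear} establishes the required linear estimate. Section~\ref{sec:example} constructs the example.

\subsection{Notation}
\begin{itemize}
\item $c$ and $C$ are positive constants that do not depend on the gluing parameters and may change from line to line. We write $A\asymp B$ if $cA\le B\le CA$.
\item $\|\cdot\|$ is the $L^2$-norm, $D=d+d^*$ acts on forms of all degrees, and Laplacians are non-negative.
\item $\chi$ is a fixed cut-off function, equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$.
\end{itemize}

\section{Background}\label{sec:background}

\subsection{$\Gt$-structures and their symmetries}

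Let $\omega_i=\langle I_i\cdot,\cdot\rangle$ be the standard hyperk\"ahler triple on $\R^4$, with $I_1I_2=I_3$. On $\R^3\oplus\R^4$ the model $\Gt$-structure and its dual 4-form are
\begin{equation}\label{eq:model}
e^{123}-\sum e^i\wedge\omega_i,\qquad \vol_{\R^4}-\sum(*e^i)\wedge\omega_i .
\end{equation}
Write $\Theta(\phi)=*_\phi\phi$. By \cite[Proposition~10.3.5]{Joy}, for small 3-forms $\xi$,
\begin{equation}\label{eq:Theta}
\Theta(\phi+\xi)=\Theta(\phi)-*\xi+f(\xi)\,\Theta(\phi)+a(\xi)\wedge\phi+Q(\xi).
\end{equation}
Here the function $f(\xi)$ and the 1-form $a(\xi)$ are defined by $f(\xi)\Theta(\phi)=\frac73*\pi_1\xi$ and $a(\xi)\wedge\phi=2*\pi_7\xi$, and $Q$ is a smooth pointwise map vanishing to second order at $0$. If $d\phi=0$, then $d\Theta(\phi)\in\Omega^5_{14}$ \cite{Bry}. The structure is torsion-free if $d\phi=0$ and $d\Theta(\phi)=0$.

If a group $G$ acts with orientation character $\det\colon G\to\{\pm1\}$, we call a 3-form $\phi$ \emph{equivariant} if $g^*\phi=\det(g)\phi$ for all $g\in G$. The metric and the 4-form of an equivariant $\Gt$-structure are invariant.

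The fixed locus $L$ of a non-trivial involution preserving a torsion-free $\Gt$-structure is a totally geodesic associative submanifold. Along $L$ the structure has the form \eqref{eq:model} with respect to the splitting $TL\oplus E$, where $E$ is the normal bundle \cite[Section~2]{JK}.

\subsection{The universal Eguchi--Hanson space}\label{sec:EH}

Let $\mathrm U(1)$ act on pairs $q=(y_1,y_2)\in\R^4\oplus\R^4$ with generator $\Xi=(y_2,-y_1)$. The quotient $\cQ=(\R^8\setminus0)/\mathrm U(1)$ is a cone over $\CP^3$. Define
\begin{gather*}
U=|q|^2,\qquad \mu_i=\omega_i(y_1,y_2),\qquad \vartheta=\Xi^\flat/U,\qquad \nu=d\vartheta,\\
\sigma_i=\tfrac12\big(\omega_i(y_1,dy_1)+\omega_i(y_2,dy_2)\big)-\mu_i\vartheta,\qquad \Omega_i=d\sigma_i+\mu_i\nu .
\end{gather*}
All of these except the connection form $\vartheta$ descend to $\cQ$. Under $y_2\mapsto-y_2$ the forms $\sigma_i,\Omega_i$ are even and $\mu_i,\vartheta,\nu$ are odd.

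For $m\in\R^3\setminus0$, the fibre $\cQ_m=\mu^{-1}(m)$ with the triple $(\Omega_i)$ is an Eguchi--Hanson space \cite{Kro}. Its $L^2$-harmonic forms are the multiples of the anti-self-dual form $\nu$ \cite{HHM}. The number $c_\nu=\int_{\cQ_m}|\nu|^2$ does not depend on $m$. The orthogonal complement of the fibres is spanned by the $I_j\Xi$; we call it horizontal. The forms $\Omega_i$ have no mixed horizontal--vertical component, because the span of $\Xi$ and the $I_j\Xi$ is quaternionic.

Every orbit contains a point with $y_1\perp y_2$ and $|y_1|\ge|y_2|$. Put $r=|y_1|$. Then $|\mu|\le r^2\le U\le 2r^2$ and
\begin{equation}\label{eq:chart}
y_2=r^{-2}\sum\mu_iI_iy_1 .
\end{equation}
The set $\{r^2=|m|\}\subset\cQ_m$ is the exceptional sphere, and $\nu$ has integral $\pm2\pi$ over it. Away from this sphere $y_1$ is unique up to sign. We call $\pm y_1\in\R^4/\pm1$ the \emph{exterior chart}.

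\begin{lemma}\label{lem:upsilon}
Let
\[ \upsilon=\frac16\sum\sigma_i\wedge\Omega_i+\frac1{3U^2}\sum\epsilon_{ijk}\,\mu_i\,d\mu_j\wedge dU\wedge\sigma_k . \]
Then $d\upsilon$ equals the vertical volume form up to terms of horizontal degree at least two.
\end{lemma}

\begin{proof}
Put $\Omega_\mu=\sum\mu_i\Omega_i$. Since $d\Omega_i=d\mu_i\wedge\nu$, up to such terms
\[ 6\,d\upsilon=\sum\Omega_i^2-\nu\wedge\Omega_\mu+\sum d\mu_j\wedge\sigma_j\wedge\nu+2U^{-2}\sum\epsilon_{ijk}\mu_i\,d\mu_j\wedge dU\wedge\Omega_k . \]
The purely vertical part is six times the volume form. The form $d\Xi^\flat$ is invariant under each $I_j$, and $i_\Xi d\Xi^\flat=-dU$. Hence for a vertical vector $X$ we have $\nu(I_j\Xi,X)=dU(I_jX)/U=-4\sigma_j(X)/U$. Since $d\mu_i(I_j\Xi)=-U\delta_{ij}$, the mixed part of $\nu$ is $4U^{-2}\sum d\mu_j\wedge\sigma_j$. It remains to show that on the fibres
\begin{equation}\label{eq:fibreidentity}
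\sigma_j\wedge(\nu-4U^{-2}\Omega_\mu)+2U^{-2}\sum_{i,k}\epsilon_{ijk}\mu_i\,dU\wedge\Omega_k=0 .
\end{equation}
By symmetry we may take $\mu=(m,0,0)$. Write $y_1=ry$ with $|y|=1$, and put $\theta_i=\omega_i(y,dy)$. Then $d\theta_1=2\theta_2\wedge\theta_3$, and cyclically. With $U'=r^2-m^2r^{-2}$, equation \eqref{eq:chart} gives
\[ \vartheta=2m\theta_1/U,\quad \Omega_1=\tfrac12d(U\theta_1),\quad \sigma_1\wedge\theta_1=0,\quad \sigma_2=\tfrac12U'\theta_2,\quad\sigma_3=\tfrac12U'\theta_3 . \]
Therefore
\begin{gather*}
\nu-4U^{-2}\Omega_\mu=-4mU^{-2}dU\wedge\theta_1,\\
dU\wedge\Omega_2=U'dU\wedge\theta_3\wedge\theta_1,\qquad dU\wedge\Omega_3=U'dU\wedge\theta_1\wedge\theta_2,
\end{gather*}
and \eqref{eq:fibreidentity} follows.
\end{proof}

To identify nearby fibres $\cQ_m$ we use a second connection. It interpolates between the horizontal distribution near the exceptional spheres and the trivial connection of the exterior chart on $\{r^2\ge2|\mu|\}$. We choose it invariant under dilations, $\mathrm{SO}(4)$ and $y_2\mapsto-y_2$, and call its parallel transport along segments in $\R^3\setminus 0$ the \emph{standard identification}.

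\section{Perturbing equivariant $\Gt$-structures with small torsion}\label{sec:perturb}

Let a finite group $G$ act on a 7-manifold $N^\circ$ with an equivariant $\Gt$-structure $\phi$. Let $s\le Cr$ be positive invariant functions. We say that $\phi$ has \emph{bounded geometry at scale $r$} if the following holds on every ball $B(x,cr(x))$: the functions $r$ and $s$ vary by a bounded factor, and after rescaling to unit radius there is a chart in which $\phi$ is uniformly positive and bounded with all derivatives. Define
\[ |u|_k=\sum_{j\le k}\sup r^j|\nabla^ju|,\qquad \|u\|_\cB=\|s^{-7/2}u\|+\sup|u|+\sup_x\, s(x)^{1/2}[u]_{C^{0,1/2}(B(x,cs(x)))} . \]
Products satisfy $\|uu'\|_\cB\le C\|u\|_\cB\min\{\|u'\|_\cB,|u'|_1\}$. Let $\cB^4$ be the Banach space of invariant 4-forms with finite norm.

\begin{theorem}\label{thm:perturb}
Let $V$ be a finite-dimensional normed space. Suppose that for all small $t>0$ and all $v\in V$ with $|v|\le t$ we are given functions $r,s$, a closed equivariant $\Gt$-structure $\phi$, an invariant 4-form $\psi$ and a linear map $J\colon V\to\cB^4$, such that $\hat\psi=\psi+J(v)$ is closed. Assume the following, with constants independent of $t$ and $v$.
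\begin{enumerate}
\item\label{h:geom} $\phi$ has bounded geometry at scale $r$, and $r^{-1}\in L^2$. There are compactly supported cut-off functions $\chi_n\nearrow1$ with $\|d\chi_n\|\to0$.
\item\label{h:err} The error $\err=\Theta(\phi)-\psi$ satisfies $\|\err\|_\cB\le Ct^{9/20}$ and $|\err|_k\le C_kt$. Moreover, $|J(v')|_k\le C_k|v'|$ for $v'\in V$.
\item\label{h:lin} There is a linear map which assigns to $F\in\cB^4$ a decomposition into invariant terms
\begin{equation}\label{eq:decomp}
F=*\xi+\zeta+J(v')+f'\,\Theta(\phi)+a'\wedge\phi,\qquad d\xi=0,\quad d\zeta=0,
\end{equation}
with $\|\xi\|_\cB+\|f'\|_\cB\le C\|F\|_\cB$ and $|v'|+|f'|_k+|a'|_k\le C_kt\|F\|_\cB$.
\item\label{h:cont} For fixed $t$ the data depend continuously on $v$: the form $\phi$ in the norm $|\cdot|_1$, and $\err$, $J$ and the map in \ref{h:lin} in the norms induced by $\|\cdot\|_\cB$.
\end{enumerate}
Then for every small $t$ there are $v$ and $\xi$ such that $\phi+\xi$ is an equivariant torsion-free $\Gt$-structure, and $\|\xi\|_\cB+|\xi|_k\le C_kt^{2/5}$ for all $k$.
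\end{theorem}

\begin{proof}
Given $F$, put $\tilde f=f(\xi)+f'$ and $\tilde a=a(\xi)+a'$. Since $|\Theta(\phi)-\hat\psi|_1\le Ct$, the map
\[ F\longmapsto\err+Q(\xi)+\tilde f\,(\Theta(\phi)-\hat\psi) \]
is a contraction of the ball $\|F\|_\cB\le t^{2/5}$, uniformly in $v$. Its fixed point depends continuously on $v$. The corresponding $v'$ satisfies $|v'|\le Ct^{7/5}\le t$. By Brouwer's theorem we can choose $v$ with $v'=v$.

The form $\xi$ then solves
\[ d\xi=0,\qquad d\big({*\xi}-Q(\xi)-\tilde f(\Theta(\phi)-\hat\psi)\big)=d\big(\err-J(v)-f'\Theta(\phi)-a'\wedge\phi\big). \]
This is a quasilinear system in divergence form whose leading coefficients are H\"older continuous and uniformly close to those of $d\oplus d*$. Hence $\xi$ is smooth, and interior $L^p$ and Schauder estimates on balls of radius $cr$ give $|\xi|_k\le C_kt^{2/5}$.

Put $\tilde\phi=\phi+\xi$ and $\tilde\psi=\Theta(\tilde\phi)$. Equations \eqref{eq:Theta} and \eqref{eq:decomp} give $\tilde\psi=\hat\psi+\zeta+\tilde f\hat\psi+\tilde a\wedge\phi$. Thus, with $b=d\tilde a$,
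\[ d\tilde\psi=d\tilde f\wedge\hat\psi+b\wedge\phi . \]
We show that $d\tilde f$ and $b$ vanish by the argument of \cite[Theorem~10.3.7]{Joy}. Take norms and type decompositions with respect to $\tilde\phi$. The forms $\tilde f,\tilde a$ are bounded, and their derivatives are $O(r^{-1})$. So $I=\|d\tilde f\|^2+\|b\|^2$ is finite. Stokes' theorem with the cut-offs $\chi_n$ yields
\[ \int b\wedge b\wedge\phi=0,\qquad\int d\tilde f\wedge b\wedge\hat\psi=0 . \]
The forms $\phi,\hat\psi$ differ from $\tilde\phi,\tilde\psi$ by $O(t^{2/5})$. Hence
\[ 2\|\pi_7b\|^2-\|\pi_{14}b\|^2=O(t^{2/5})I,\qquad\langle d\tilde f\wedge\tilde\psi,\pi_7b\wedge\tilde\phi\rangle_{L^2}=O(t^{2/5})I . \]
Since $\pi_7d\tilde\psi=0$, we also have $\|d\tilde f\wedge\tilde\psi+\pi_7b\wedge\tilde\phi\|^2=O(t^{4/5})I$. Together these give $I\le Ct^{2/5}I$, so $I=0$.
\end{proof}

\section{Approximate $\Gt$-structures from gluing data}\label{sec:approx}

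\begin{definition}\label{def:data}
A set of \emph{gluing data} consists of
\begin{itemize}
\item a compact connected 7-manifold $M$ with a torsion-free $\Gt$-structure $\phi_0$, and a non-trivial involution $\iota$ preserving $\phi_0$ with fixed locus $L\ne\emptyset$;
\item a finite group $G$ acting on $M$, with $\iota$ in its centre, for which $\phi_0$ is equivariant;
\item a harmonic 1-form $\lambda$ on $L$ which is $\kappa$-equivariant for a character $\kappa\colon G\to\{\pm1\}$, that is, $g^*\lambda=\kappa(g)\lambda$.
\end{itemize}
We require that the zero set $Z$ of $\lambda$ is empty or a single $G$-orbit, and that for $p\in Z$:
\begin{enumerate}
\item\label{d:order} $|\lambda|\asymp\operatorname{dist}(p,\cdot)^3$ near $p$;
\item\label{d:minus} some element of the stabiliser $G_p$ acts as $-1$ on $T_pM$;
\item\label{d:trans} for every germ $h$ of a harmonic function on $L$ at $p$ which is $\kappa$-equivariant under $G_p$, there is a $\kappa$-equivariant harmonic 1-form $\gamma$ on $L$ with $\nabla\gamma(p)=\nabla dh(p)$.
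\end{enumerate}
\end{definition}

The leading term of $\lambda$ at $p$ is the differential of a quartic, so $\kappa=1$ on the element in \ref{d:minus}. The germs $h$ in \ref{d:trans} are therefore even in normal coordinates.

Fix gluing data and put $\psi_0=\Theta(\phi_0)$. Identify a tubular neighbourhood of $L$ with a disc bundle in $E$ by the exponential map. Let $r$ be the distance to $L$ there, extended to a positive invariant function on $M\setminus L$.

We also fix a smooth invariant function $\rho>0$ on $M\setminus Z$, with $\rho=1$ if $Z=\emptyset$. In Fermi coordinates $(x,y)\in T_pL\oplus E_p$ near $p\in Z$, it is a function of $(|x|,|y|)$ which is homogeneous of degree one and equals $|x|$ for $|y|\le|x|$. On the tube $\{r\le2c_0\rho\}$, for a small constant $c_0$, it is pulled back from $L\setminus Z$. Put
\[ s=t\rho^{3/2}. \]

\paragraph{The parameters.} Let $\mathcal H_k$ be the space of germs along $Z$ of $\kappa$-equivariant harmonic functions on $L$ that are $O(\rho^k)$. Let $V$ be a complement of $\mathcal H_5$ in $\mathcal H_4$; it is finite-dimensional. For $v\in V$ choose a 1-form $\beta_v$ near $Z$ with $d\beta_v=*dv$, linearly and equivariantly. With a fixed invariant cut-off function $\chi_0$ equal to $1$ near $Z$, put
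\[ \lambda_v=\lambda+d(\chi_0v),\qquad b_v=*d(\chi_0v)-d(\chi_0\beta_v). \]
Then $b_v$ has compact support in $L\setminus Z$, and $db_v=d*\lambda_v$. For $|v|\le t$ and small $t$ we have $|\lambda_v|\asymp\rho^3$ and $|\nabla^k\lambda_v|\le C_k\rho^{3-k}$.

\paragraph{The manifold.} Let $\cQ_E\to L$ be the bundle with fibre $\cQ$ associated with $E$. The moment map becomes a map $\mu=\sum\mu_ie^i\colon\cQ_E\to T^*L$. Consider the submanifold $\{\mu=t^2\lambda_v\}\subset\cQ_E$, truncated at the radius of the tubular neighbourhood. Define $N^\circ$ by gluing it to
\[ \big(M\setminus\{r^2\le t^2|\lambda_v|\}\big)/\iota \]
by means of the exterior chart. The functions $r,\rho,s$ are defined on $N^\circ$ and satisfy $cs\le r\le C\rho$. The group $G$ acts on $N^\circ$; on $\cQ_E$ the action is
\begin{equation}\label{eq:lift}
g\,[y_1,y_2]=[gy_1,\det(g)\kappa(g)\,gy_2].
\end{equation}
The standard identification of fibres identifies the manifolds for different $v$ equivariantly.

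\paragraph{The forms.} Using the Levi-Civita connection we regard
\[ S=\sum e^i\wedge\sigma_i,\qquad T=\upsilon-\sum(*e^i)\wedge\sigma_i \]
as forms on $\cQ_E$. Let $S^0,T^0$ be their restrictions to $\{y_2=0\}=(E\setminus0)/\pm1$. Since $\phi_0$ is parallel and $L$ is totally geodesic, the closed forms $\phi_0-\vol_L-dS^0$ and $\psi_0-dT^0$ are $O(r^2)$. Let $S',T'$ be their radial primitives, which are $O(r^3)$.

Put $\cout=\chi(r/c_0\rho)$ and $\cin=\chi(r/C_0s)$, where $C_0$ is so large that $\cin=1$ on $\{r^2\le2t^2|\lambda_v|\}$. In the exterior chart define
\begin{align*}
\hat\nu&=d(\cout\vartheta),\\
\phi&=\phi_0+d\big(\cout(S-S^0)-\cin S'\big)-t^2\lambda_v\wedge\hat\nu,\\
\psi&=\psi_0+d\big(\cout(T-T^0)-\cin T'\big)-t^2(*\lambda_v)\wedge\hat\nu,\\
J(v')&=t^2b_{v'}\wedge\hat\nu .
\end{align*}
Where $\cin=1$, the form $\hat\nu$ is the curvature of a connection, and
\[ \phi=\vol_L+dS-\mu\wedge\hat\nu,\qquad\psi=dT-(*\mu)\wedge\hat\nu. \]
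So all these forms extend smoothly to $N^\circ$. The forms $\hat\nu$, $\phi$ and $\psi+J(v)$ are closed. Under $G$, the form $\hat\nu$ transforms by $\det\cdot\kappa$, the form $\phi$ is equivariant, and $\psi$ and $J(v')$ are invariant.

\begin{proposition}\label{prop:preglue}
For small $t$ and $|v|\le t$, the form $\phi$ is a $\Gt$-structure with the following properties. The pointwise estimates also hold for the $k$-th derivatives, with an additional factor $r^{-k}$.
\begin{enumerate}
\item On $\{r\ge2C_0s\}$ we have $\phi-\phi_0=O(s^4r^{-4})$. On $\{r\le c_0\rho\}$, the form $\phi$ differs by $O(r^2+s^4\rho^{-2}r^{-2})$ from the form \eqref{eq:model} built from $TL$ and the hyperk\"ahler triple of the fibres.
\item $\err=O(s^4\rho^{-2}r^{-2})$, and $\err=0$ for $r\ge2c_0\rho$.
\item Over each point of $L\setminus Z$, the difference between $\hat\nu$ and the harmonic form $\nu$ of the fibre has fibrewise $L^2$-norm $O(s/\rho)$.
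\end{enumerate}
Hypotheses \ref{h:geom} and \ref{h:err} of Theorem~\ref{thm:perturb} hold, and $\phi,\err,J$ are continuous in $v$ as required in hypothesis \ref{h:cont}.
\end{proposition}

\begin{proof}
Extend the invariant forms
\[ \Phi=e^{123}-\sum e^i\wedge\Omega_i,\qquad\Psi=d\upsilon-\sum(*e^i)\wedge\Omega_i \]
on $\R^3\times\cQ$ to $\cQ_E$ by the Levi-Civita connection, and restrict them to $N^\circ$. A unit vector in $TL$ has a unique lift to $N^\circ$ whose $\cQ$-component is orthogonal to the fibres of $\mu$. This component has length at most $t^2|\nabla\lambda_v|U^{-1/2}\le Cs^2/(\rho r)$. The forms $\Omega_i$ and $d\upsilon$ are bounded by homogeneity. They have no terms of horizontal degree one, by Section~\ref{sec:EH} and Lemma~\ref{lem:upsilon}. So in the resulting splitting of $TN^\circ$, the pair $(\Phi,\Psi)$ equals \eqref{eq:model} up to $O(s^4\rho^{-2}r^{-2})$. In particular,
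\begin{equation}\label{eq:flaterror}
\Theta(\Phi)-\Psi=O(s^4\rho^{-2}r^{-2}).
\end{equation}
The forms $\vol_L+dS-\mu\wedge d\vartheta$ and $dT-(*\mu)\wedge d\vartheta$ on $\cQ_E$ differ from $\Phi$ and $\Psi$ by terms linear in the curvature of $E$. These terms are homogeneous of size $O(r^2)$ and even in $y_2$. For $r\le2C_0s$ it follows that $\phi-\Phi$ and $\psi-\Psi$ are $O(s^2)$. This proves the first two claims there.

Now let $2C_0s\le r\le c_0\rho$. By \eqref{eq:chart}, $|\nabla^ky_2|\le Cs^2r^{-1-k}$. A homogeneous form which is even in $y_2$ therefore differs from its restriction to $\{y_2=0\}$ by a relative error $O(s^4r^{-4})$. Marking such restrictions by a superscript $0$, we obtain
\[ \Phi-\Phi^0=O(s^4r^{-4}),\qquad\phi_0-\Phi^0=O(r^2),\qquad\phi-\phi_0=\Phi-\Phi^0+O(s^4r^{-2}), \]
and the same for the 4-forms. Since $\Theta(\phi_0)=\psi_0$ and $\Theta(\Phi^0)=\Psi^0$, Taylor's theorem gives $\err=\Theta(\Phi)-\Psi+O(s^4r^{-2})$. Now apply \eqref{eq:flaterror}. On $\{c_0\rho\le r\le2c_0\rho\}$ all terms added to $\phi_0$ and $\psi_0$ are $O(s^4\rho^{-4})$.

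The components of $\hat\nu$ involving a direction in $L$ are $O(s^2\rho^{-1}r^{-3})$. The cut-off changes $\nu$ by $O(s^2r^{-4})$ on $\{r\ge c_0\rho\}$. This gives the third claim.

All expressions above are smooth and homogeneous in the fibre variables, so each derivative costs a factor $Cr^{-1}$. This also gives bounded geometry at scale $r$. For the cut-offs in hypothesis~\ref{h:geom} take $1-\chi(n\rho)$. The second claim gives $|\err|_k\le C_kt^2$ and
\[ \|s^{-7/2}\err\|^2\le C\int_Ls\rho^{-4}\log(\rho/s)\,\vol_L\le Ct|\log t| . \]
The bound on $J$ follows from $|\nabla^k\hat\nu|\le Cs^2r^{-4-k}$, since $\rho\asymp1$ on its support. Finally, $|\nabla^k\partial_v\lambda_v|\le C_k\rho^{3-k}$ implies $|\partial_v\phi|_1\le C$ under the standard identification. The forms $J(v')$ have compact support, and $\err$ is continuous in $v$ by the second claim and dominated convergence.
\end{proof}

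\begin{proposition}\label{prop:shape}
Let $t$ be small and let $\phi+\xi$ be torsion-free with $\|\xi\|_\cB$ small. Then the completion of $N^\circ$ is $N^\circ\cup Z$, and it has all the properties stated in Theorem~\ref{thm:A}. Moreover, $\pi_1(N^\circ)=\Pi/\Pi_0$. Here $\Pi$ is the group of lifts of $1$ and $\iota$ to the universal cover of $M$, and $\Pi_0$ is generated by the lifts of $\iota$ that have a fixed point.
\end{proposition}

\begin{proof}
On the end of $N^\circ$ at $p\in Z$, the function $\rho$ is a proper submersion with $|d\rho|\asymp1$. Its level sets $Y_p$ are connected and have diameter $O(\rho)$. So the completion adds one point, whose neighbourhood is a cone over $Y_p$.

Finiteness of $\|\xi\|_\cB$ implies $\xi\to0$ as $\rho\to0$. Also $s/\rho\to0$. By Proposition~\ref{prop:preglue}, the rescalings of the metric at $p$ therefore converge to the flat metric on $\R^3\times(\R^4\setminus0)/\pm1$. The projection of a thin tube $\{r\le\varepsilon\rho\}$ to $L$ is almost a Riemannian submersion, with fibres of diameter $O(\varepsilon\rho)$. This identifies the tangent cone.

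The link is $Y_p=Y'\cup(D^3\times\mathbb{RP}^3)$, where $Y'$ is a bundle of truncated Eguchi--Hanson spaces over $S^2$. It is simply connected by van Kampen's theorem. We have $H_2(Y')=\Z^2$, $H_3(Y')=0$, $H_2(Y_p,Y')=0$ and $H_3(Y_p,Y')=\Z$. The generator of the last group maps to a section of $Y'\to S^2$. Hence $H_2(Y_p)=\Z$ and $H_3(Y_p)=0$, and Poincar\'e duality gives the remaining groups.

In the exterior chart, the circle bundle over $\cQ_E$ is induced by the double cover $M\setminus L\to(M\setminus L)/\iota$. So it extends over $N^\circ$. Let $\varpi$ be its first Chern class. After trivialising $E$, a neighbourhood of $p$ in $N$ is a neighbourhood of the origin in
\[ \{(x,[q])\in\R^3\times(\cQ\cup\{0\}):\mu(q)=t^2\lambda_v(x)\}. \]
The preimages of a generic small $[q]$ under the second projection are the solutions $x$ of $t^2\lambda_v(x)=\mu(q)$. So the induced map $Y_p\to\CP^3$ has degree $\pm\operatorname{ind}_p\lambda_v=\pm\operatorname{ind}_p\lambda$. It pulls back a generator of $H^2$ to $\varpi$. It also pulls back the stable tangent bundle to that of $Y_p$, because $N^\circ$ is cut out transversally by three equations. This gives the formulae for $\varpi^3$ and $p_1$.

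We have $\pi_1((M\setminus L)/\iota)=\Pi$. Gluing in the simply connected fibres kills exactly the loops in the normal $\mathbb{RP}^3$'s, whose conjugates generate $\Pi_0$.

Suppose that $N^\circ$ is simply connected and its holonomy is not $\Gt$. The holonomy is then trivial, $\mathrm{SU}(2)$ or $\mathrm{SU}(3)$ \cite[Theorem~10.2.1]{Joy}, so there is a non-zero parallel 1-form $dh$. The function $h$ is bounded because the diameter is finite. Thus $\int\chi_n|dh|^2=-\int h\langle d\chi_n,dh\rangle\to0$, a contradiction.
\end{proof}

\section{Linear analysis}\label{sec:linear}

This section verifies hypothesis \ref{h:lin} of Theorem~\ref{thm:perturb}. We put $\beta=21/4$, so that $s^{-7/2}=t^{-7/2}\rho^{-\beta}$.

\subsection{A model operator on $\R^3\times\text{ALE}$}

\begin{lemma}\label{lem:model}
For every compactly supported form $u$ on $\R^3\times\cQ_m$ there is a form $b$ on $\R^3$, supported in the projection of $\operatorname{supp}u$, with $\|r^{-1}(u-b\wedge\nu)\|\le C\|Du\|$. The constant does not depend on $m\neq0$.
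\end{lemma}

\begin{proof}
By scaling we may take $|m|=1$. The curvature of $\cQ_m$ is $O(r^{-6})$. For forms on $\cQ_m$, the Weitzenb\"ock formula and Hardy's inequality give
\[ \|\nabla u\|+\|u/r\|\le C(\|Du\|+\|u\|_{L^2(K)}) \]
for a compact set $K$. So $D$ has closed range on the completion in the norm on the left. An element of its kernel decays, and is then $O(r^{-3})$ because $D$ has no homogeneous solutions on $\R^4\setminus0$ of order in $(-3,0)$. It is thus $L^2$-harmonic, hence a multiple of $\nu$. This proves the estimate on each fibre. Now integrate over $\R^3$ and use $\|Du\|^2=\|D_{\R^3}u\|^2+\|D_{\cQ_m}u\|^2$.
\end{proof}

We consider two kinds of sequences of regions in the manifolds $N^\circ$ with parameters $(t_n,v_n)$.
\begin{enumerate}
\item[(I)] $t_n\to0$, and the region is $\{\rho\ge c\}$.
\item[(II)] Lengths, including $r$, $s$ and $\rho$, are divided by numbers $R_n\to0$, and the region is $\{1\le\rho\le K\}$ after rescaling.
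\end{enumerate}
In both cases $\rho\asymp1$ and $s\asymp s_n$ on the region, for numbers $s_n\to0$. The ambient pair converges smoothly to $(M_\infty,L_\infty)$, which is $(M,L)$ in case (I) and $(\R^7,\R^3)$ in case (II). Put $r_n=s_n^{3/4}$.

Consider pairs $(u,b)$ consisting of an $\iota$-invariant $L^2$-form on $M_\infty$ and an $L^2$-form on $L_\infty$, with norm given by $\frac12\|u\|^2+c_\nu\|b\|^2$. We say that forms $u_n$ \emph{converge to} $(u,b)$ if
\[ \|u_n-1_{\{r\ge2r_n\}}u-b\wedge\hat\nu\|\to0 . \]
By Proposition~\ref{prop:preglue}, inner products pass to such limits, and $*u_n$ converges to $(*u,-*b)$.

\begin{lemma}\label{lem:compact}
Let $u_n$ be smooth forms supported in the regions above, with $\|u_n\|+\|Du_n\|\le C$. Then a subsequence converges to a pair $(u,b)$ of class $H^1$, and
\[ \|\rho^{\beta+1}(Du,Db)\|\le\liminf\|\rho^{\beta+1}Du_n\|. \]
\end{lemma}

\begin{proof}
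\textbf{Step 1: the region $r\le2r_n$.} Take a partition of unity on $L$ at scale $s_n^{1/2}$ with bounded overlap, and multiply it by $\chi(r/s_n^{1/2})$. Call the resulting functions $\chi_i$. The standard identification maps the support of $\chi_i$ into a product $\R^3\times\cQ_{m_i}$. The two metrics differ there by $O(s_n^{1/2})$, and their first derivatives by $O(s_n^{-1/2})$. The Weitzenb\"ock formula gives $\|\nabla u_n\|\le C/s_n$. Hence the product operators $D_i$ satisfy
\[ \sum_i\|D_i(\chi_iu_n)\|^2\le C\big(\|Du_n\|^2+s_n^{-1}\|u_n\|^2+s_n\|\nabla u_n\|^2\big)\le C/s_n . \]
Let $\nu_i$ be the harmonic form of $\cQ_{m_i}$. Lemma~\ref{lem:model} provides forms $b_{n,i}$ with $\sum_i\|b_{n,i}\|^2\le C$ and
\[ \Big\|u_n-\sum_ib_{n,i}\wedge\nu_i\Big\|_{L^2(r\le2r_n)}\le Cr_ns_n^{-1/2}=Cs_n^{1/4}. \]
The fibrewise $L^2$-norm of $\nu_i$ on $\{r\ge r_n\}$ is $O(s_n^{1/2})$. With $b_n=\sum_ib_{n,i}$ we conclude
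\begin{equation}\label{eq:core}
\|1_{\{r\le2r_n\}}u_n-b_n\wedge\hat\nu\|\to0,\qquad\|u_n\|_{L^2(r_n\le r\le2r_n)}\le Cs_n^{1/4}.
\end{equation}

\textbf{Step 2: the region $r\ge2r_n$.} Fix $\varepsilon>0$. If $r_0$ is small and $n$ is large, then on $\{r_n\le r\le2r_0\}$ the metric is as close as we wish to the bundle metric of $E$, and $r^2|\mathrm{Rm}|$ is as small as we wish. Hardy's inequality on $\R^4$ has constant $1$. Together with the Weitzenb\"ock formula it gives $(1-\varepsilon)\|w/r\|\le\|Dw\|$ for forms $w$ supported in this set. Take
\[ w=r^{2/3}\chi(r/r_0)\big(1-\chi(r/r_n)\big)u_n. \]
By \eqref{eq:core},
\[ \|Dw\|\le(\tfrac23+\varepsilon)\|w/r\|+C+Cr_n^{-1/3}s_n^{1/4}. \]
Since $r_n^{-1/3}s_n^{1/4}=1$, the norms $\|r^{-1/3}u_n\|_{L^2(r\ge2r_n)}$ are bounded. With Rellich's theorem away from $L$, this shows that a subsequence of $1_{\{r\ge2r_n\}}u_n$ converges in $L^2$ to a form $u$. We have $Du\in L^2$ away from $L_\infty$. This remains true in the weak sense across $L_\infty$, because in codimension four the gradients of the cut-offs $\chi(r/\varepsilon)$ tend to zero in $L^2$. So $u\in H^1$.

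\textbf{Step 3: convergence of $b_n$.} Define $\hat b_n$ by $c_\nu\langle\hat b_n,b'\rangle=\langle u_n,b'\wedge\hat\nu\rangle$ for all forms $b'$ on $L$. By \eqref{eq:core}, $\|\hat b_n-b_n\|\to0$. Since $\hat\nu$ is closed,
\begin{equation}\label{eq:dstar}
c_\nu\langle d^*\hat b_n,b'\rangle=\langle d^*u_n,b'\wedge\hat\nu\rangle .
\end{equation}
Both $du_n$ and $d^*u_n$ are bounded in $L^2$, so $d^*\hat b_n$ is bounded in $L^2$. The same construction applied to $*u_n$ gives forms with bounded codifferential which differ from $-*\hat b_n$ by $o(1)$ in $L^2$. So $D\hat b_n$ is the sum of a bounded sequence in $L^2$ and a null sequence in $H^{-1}$. By ellipticity, a subsequence of $\hat b_n$ converges in $L^2$ to some $b\in H^1$.

Equation \eqref{eq:dstar} for $u_n$ and $*u_n$ shows that $\langle Du_n,b'\wedge\hat\nu\rangle\to c_\nu\langle Db,b'\rangle$. The last claim follows by testing $Du_n$ against $u'+b'\wedge\hat\nu$, with $u'$ supported away from $L_\infty$.
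\end{proof}

\begin{lemma}\label{lem:end}
There is $\rho_0>0$ such that for all small $t$, all $|v|\le t$ and all forms $u$ with compact support in $\{\rho\le\rho_0\}\subset N^\circ$,
\[ \|\rho^\beta u\|\le C\|\rho^{\beta+1}Du\| . \]
\end{lemma}

\begin{proof}
On $\R^k\setminus0$ the operator $|x|D$ equals, up to a pointwise isometry, $|x|\partial_{|x|}-A$. Here $A$ is a self-adjoint operator on the sphere with integer spectrum. Since $\beta+k/2\notin\Z$, Fourier transform in $\log|x|$ gives the inequality on $\R^7\setminus0$ and on $\R^3\setminus0$, with some constant $C_1$.

Fix $K>1$. For sufficiently small $R$ the inequality holds with constant $2C_1$ for forms supported in $\{R\le\rho\le KR\}$. Otherwise, Lemma~\ref{lem:compact} in case (II) would produce a pair violating the Euclidean inequalities.

Now choose functions $\chi_j$ of $\rho$, supported in such annuli, with $\sum\chi_j^2=1$ and $\sum\rho^2|d\chi_j|^2\le C(\log K)^{-2}$. Then
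\[ \|\rho^\beta u\|^2\le8C_1^2\big(\|\rho^{\beta+1}Du\|^2+C(\log K)^{-2}\|\rho^\beta u\|^2\big). \]
For large $K$ the last term is absorbed.
\end{proof}

\subsection{Vanishing of the invariant obstructions}

We now consider case (I) and invariant forms. Their limits are pairs $(u,b)$ in which $u$ is invariant and $b$ transforms by $\det\cdot\kappa$. Let $\mathcal L$ be the Hilbert space of such pairs with $\|\rho^{-\beta}(u,b)\|<\infty$. We call a smooth pair in $\mathcal L$ \emph{admissible} if it vanishes near $Z$ and is of one of the following types.
\begin{enumerate}
\item[(a)] $(u,b)$, where $u$ vanishes near $L$ and has no part of degree 4, and $b$ has no part of degree 2.
\item[(b)] $(\zeta,b)$, for a closed 4-form $\zeta$ and a closed 2-form $b$.
\item[(c)] $(*\xi,-*b)$, for a closed 3-form $\xi$ and a closed 1-form $b$.
\item[(d)] $(f'\psi_0+a'\wedge\phi_0,0)$, where the function $f'$ and the 1-form $a'$ vanish near $L$.
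\item[(e)] $(0,b_{v'})$, for $v'\in V$.
\end{enumerate}
Near $L$, a closed form $\zeta$ is the pullback of $\zeta|_L$ plus $d\zeta'$, where $\zeta'=O(r)$ is the radial primitive. So $\hat\zeta=\zeta-d(\cin\zeta')$ is a uniformly bounded closed form on $N^\circ$. We \emph{transplant} admissible pairs of the five types to the invariant forms
\[ u+b\wedge\hat\nu,\qquad\hat\zeta+b\wedge\hat\nu,\qquad*(\hat\xi+b\wedge\hat\nu),\qquad f'\Theta(\phi)+a'\wedge\phi,\qquad b_{v'}\wedge\hat\nu \]
on $N^\circ$, respectively. As $t\to0$, each transplant converges to its pair.

\begin{proposition}\label{prop:dense}
The admissible pairs span a dense subspace of $\mathcal L$.
\end{proposition}

\begin{proof}
Let $\mathcal L'$ be the closure of the span. By type (a), it suffices to show that $\mathcal L'$ contains $(F,0)$ for smooth 4-forms $F$ on $M$ and $(0,F)$ for smooth 2-forms $F$ on $L$, in both cases vanishing near $Z$. All choices below are made equivariantly, by averaging.

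We have
\begin{equation}\label{eq:integrable}
\rho^{2-\beta}\in L^2(M),\qquad\rho^{4-\beta}\in L^2(L).
\end{equation}
A smooth closed form which is $O(\rho^k)$ has a primitive near $Z$ which is $O(\rho^{k+1})$, and we may cut off this primitive. So $\mathcal L'$ contains the pairs as in (b) and (c) which, instead of vanishing near $Z$, are $O(\rho^2)$ on $M$ and $O(\rho^4)$ on $L$. It also contains those as in (d) for all smooth $f',a'=O(\rho^2)$.

\textbf{Forms on $M$.} By Hodge theory, $F=\zeta+*\xi$ with $\zeta$ and $\xi$ closed. Since $\mathfrak{gl}(7)\cdot\phi_0=\Lambda^3$, there is an invariant vector field $X$ vanishing on $Z$ with $L_X\phi_0=\xi$ on $Z$. By \eqref{eq:Theta}, $*L_X\phi_0=-L_X\psi_0+f'\psi_0+a'\wedge\phi_0$ for some $f',a'$. After changing $\xi$ and $\zeta$ by closed forms, we thus have
\[ F=\zeta+*\xi+f'\psi_0+a'\wedge\phi_0,\qquad\xi=0\text{ on }Z. \]
Since $Z$ is one orbit, subtracting a constant makes $f'$ vanish on $Z$. Subtracting an exact 1-form does the same for $a'$. Both changes are compensated by adding closed forms to $\zeta$. Then $\zeta$ vanishes on $Z$ as well.

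Each of the four terms is an invariant 4-form. By condition~\ref{d:minus} of Definition~\ref{def:data}, its coefficients in normal coordinates at $p\in Z$ are even functions. So each term is $O(\rho^2)$, and $(F,0)\in\mathcal L'$.

\textbf{Forms on $L$.} Again $F=\zeta+*\xi$ with $\zeta$ and $\xi$ closed. Near $Z$ we have $*\xi=-\zeta$. So $\xi=dh$ there, for a $\kappa$-equivariant harmonic function $h$ vanishing on $Z$. Take $\gamma$ as in condition~\ref{d:trans} of Definition~\ref{def:data}, and replace $(\zeta,\xi)$ by $(\zeta+*\gamma,\xi-\gamma)$. The new $h$ is even and has zero Hessian, so it lies in $\mathcal H_4$. Choose $v'\in V$ with $h-v'\in\mathcal H_5$. Then
\[ F=\big(\zeta+d(\chi_0\beta_{v'})\big)+*\big(\xi-d(\chi_0v')\big)+b_{v'} . \]
Both brackets are closed and $O(\rho^4)$. Hence $(0,F)\in\mathcal L'$.
\end{proof}

\begin{remark}
The function $\rho^{1-\beta}$ does not lie in $L^2(M)$, so linear terms of $\xi$ and $\zeta$ at $Z$ would obstruct the argument. On $L$ the same is true of linear and cubic terms of $h$. These are the obstructions that the orientation-reversing symmetry removes.
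\end{remark}

\subsection{The linear estimate}

\begin{proposition}\label{prop:linear}
The forms of Section~\ref{sec:approx} satisfy hypotheses \ref{h:lin} and \ref{h:cont} of Theorem~\ref{thm:perturb}.
\end{proposition}

\begin{proof}
Choose a sequence of admissible pairs with dense span, and let $e_1,e_2,\dots$ be their transplants. We claim that there is an $n$ such that for all small $t$, all $|v|\le t$ and all compactly supported invariant forms $u$,
\begin{equation}\label{eq:apriori}
\|\rho^\beta u\|^2\le n\Big(\|\rho^{\beta+1}Du\|^2+\sum_{i\le n}\langle u,e_i\rangle^2\Big).
\end{equation}
Otherwise there are $t_n\to0$, $v_n$ and $u_n$ with $\|\rho^\beta u_n\|=1$, for which the bracket is less than $1/n$. Apply Lemma~\ref{lem:compact} in case (I) to cut-offs of $u_n$. A diagonal subsequence converges on every region $\{\rho\ge c\}$ to a pair $(u,b)$ with $\|\rho^\beta(u,b)\|\le1$. Lemma~\ref{lem:end} gives
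\[ 1\le C\big(\|\rho^{\beta+1}Du_n\|+\|u_n\|_{L^2(\rho\ge\rho_0/2)}\big), \]
so $(u,b)\ne0$. But $(u,b)$ defines a continuous functional on $\mathcal L$ that vanishes on a dense subspace, by Proposition~\ref{prop:dense}. This proves \eqref{eq:apriori}.

Let $F\in\cB^4$. By \eqref{eq:apriori} and the Riesz representation theorem, there are an invariant form $u$ and numbers $c_i$, depending linearly on $F$, with
\[ F=Du+\sum_{i\le n}c_ie_i,\qquad\|\rho^{-\beta-1}u\|+\sum|c_i|\le C\|\rho^{-\beta}F\|\le Ct^{7/2}\|F\|_\cB . \]
Compactly supported forms $w$ satisfy $\|dw\|^2+\|d^*w\|^2=\|Dw\|^2$. Applying this to cut-offs of $\rho^{-\beta}u$ gives
\[ \|\rho^{-\beta}du\|+\|\rho^{-\beta}d^*u\|\le C\|\rho^{-\beta}F\|. \]

Now take the part of degree four of the equation for $F$. Type (a) does not contribute. Collect $du$ and type (b) into $\zeta$, and collect $d^*u$ and type (c) into $*\xi$. Types (d) and (e) give the remaining terms of \eqref{eq:decomp}. The pair $(f',a')$ lies in a fixed finite-dimensional space $W$ and has size $O(t^{7/2})\|F\|_\cB$. Since $b_{v'}\wedge\hat\nu=t^{-2}J(v')$, we have $|v'|\le Ct^{3/2}\|F\|_\cB$. Moreover, $\|s^{-7/2}\xi\|\le C\|F\|_\cB$.

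Put $F'=F-J(v')-f'\Theta(\phi)-a'\wedge\phi$. Then $\|F'\|_\cB\le C\|F\|_\cB$, and $\xi$ solves $d\xi=0$, $d*\xi=dF'$. The interior Schauder estimate bounds the scaled H\"older norm of $\xi$ on a ball of radius $cs$ by that of $F'$ plus $s^{-7/2}\|\xi\|_{L^2}$ on the doubled ball. Hence $\|\xi\|_\cB+\|\zeta\|_\cB\le C\|F\|_\cB$.

It remains to arrange continuity. Fix $t$ and identify the manifolds for different $v$. The right-hand side of \eqref{eq:decomp} defines operators $P_v$ on the fixed Banach space of tuples $(\xi,\zeta,v',f',a')$ with $\xi,\zeta$ closed and $(f',a')\in W$. They are norm-continuous in $v$, and we have found right inverses $R_v$ satisfying the required bounds. For $v$ near $v_0$, the right inverse $R_{v_0}(P_vR_{v_0})^{-1}$ is continuous in $v$ and satisfies these bounds with doubled constants. Patch these with a partition of unity on $\{|v|\le t\}$.
\end{proof}

Theorem~\ref{thm:A} now follows from Theorem~\ref{thm:perturb} and Propositions~\ref{prop:preglue}, \ref{prop:shape} and~\ref{prop:linear}. For $Z=\emptyset$ we recover an equivariant form of the theorem of \cite{JK}, with the estimate $|\xi|_k\le C_kt^{2/5}$. We use this case to build the example.

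\section{An example}\label{sec:example}

We resolve a quotient of $\mathbb T^3\times\mathrm{K3}$ by $\Z_2^2$ in two steps. The first step produces a smooth manifold $M$. The fixed locus of the remaining involution on $M$ consists of pieces of the form (circle $\times$ surface)$/\Z_2$, joined by thin necks. We start from a harmonic 1-form which vanishes to third order along circles, and break these circles into points by sending a small flux through the necks.

\subsection{A real K3 surface}

For $a\in[0,\frac14]$ let $X_a\subset\CP^4$ be given by
\begin{align*}
z_2^2+z_3^2&=6z_0^2+2(1-4a)z_1^2+4z_4^2,\\
z_0(z_2^2-z_3^2)&=2z_1\big(az_1^2+(3a-4)z_0^2-z_4^2\big).
\end{align*}
In the chart $z_0=1$, with $z=z_1$ and $P(z)=(1+az)(z-1)(z-3)$, the equations read
\begin{equation}\label{eq:affine}
z_2^2=P(z)+(2-z)z_4^2,\qquad z_3^2=P(-z)+(2+z)z_4^2 .
\end{equation}

\begin{lemma}
For $a\in(0,\frac14]$, the surface $X_a$ is a smooth K3 surface. The only singularities of $X_0$ are four nodes at $[0:1:\pm1:\pm1:0]$.
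\end{lemma}

\begin{proof}
The polynomials $P(z)P(-z)(4-z^2)$ and
\[ (2+z)P(z)-(2-z)P(-z)=2z\big((1-2a)z^2+6a-5\big) \]
have only simple roots. By the first fact, neither equation in \eqref{eq:affine} has vanishing differential on $X_a$. If the two differentials were proportional, then $z_2=z_3=0$ and $z_4\ne0$, and the second polynomial would have a double root.

On $\{z_0=0\}$ the equations force $(z_2,z_3)\ne0$. So at a singular point the differential of the cubic vanishes, that is, $z_2^2=z_3^2$, $z_4^2=3az_1^2$ and $z_1z_4=0$. This happens only for $a=0$ and at the four listed points. There $z_0$, $z_4$ and $z_2^2-z_3^2$ are coordinates on the quadric, and the cubic has non-degenerate Hessian in them.
\end{proof}

Let $a>0$ and write $X=X_a$. Let $j_1$ change the sign of $z_4$, let $j_3$ be complex conjugation, and put $j_2=j_1j_3$. These commute with the automorphisms
\[ A=[z_0:-z_1:-z_3:z_2:z_4],\qquad B=[z_0:z_1:-z_2:z_3:-z_4]. \]
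Let $\omega_1$ be the Ricci-flat K\"ahler form in the hyperplane class, given by Yau's theorem. Complete it to a hyperk\"ahler triple with $\omega_2+i\omega_3$ a real multiple of $i\,dz\wedge dz_4/(z_2z_3)$. Then $A$ and $B$ preserve the triple, while $j_k$ preserves $\omega_k$ and reverses the other two forms.

The curve $\Sigma=\Fix(j_1)=X\cap\{z_4=0\}$ is a canonical curve of genus four. The holomorphic form $dz/(z_2z_3)$ corresponds to the linear form $z_0$. Its divisor is therefore $3p+3\bar p$, where $p=[0:0:1:i:0]$. Put
\[ \alpha=\operatorname{Re}\frac{dz}{z_2z_3}\in\Omega^1(\Sigma). \]
This form is invariant under $A$ and the $j_k$, and odd under $B$. The map $B$ exchanges $p$ and $\bar p$. The map $A$ fixes $p$ and rotates $T_p\Sigma$ by a right angle, as one sees in the coordinate $z_1/z_2$. Since $A$ preserves the holomorphic 2-form, $A^2=-1$ on $T_pX$.

\begin{lemma}\label{lem:real}
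The real locus $\Sigma'=\Fix(j_3)$ consists of two tori $\Sigma'_1,\Sigma'_2$, each invariant under $A$, $B$ and the $j_k$. The set $\Gamma_1=\Sigma\cap\Sigma_1'$ is a circle lying over $z\in[-1,1]$, and $\Gamma_2=\Sigma\cap\Sigma_2'$ consists of two circles lying over $\pm[3,1/a]$.

There is a nowhere vanishing harmonic 1-form on $\Sigma'$, also denoted by $\alpha$, which has the same symmetries as $\alpha\in\Omega^1(\Sigma)$ and the same periods on these circles. Both forms restrict to nowhere vanishing forms on the circles.
\end{lemma}

\begin{proof}
By Ehresmann's theorem, the equivariant topology can be computed at $a=\frac14$. Normalise real points by $z_2^2+z_3^2=6z_0^2+4z_4^2=1$; this defines a torus. The remaining equation is
\[ z_1^3-(1+7z_0^2)z_1-2z_0(z_2^2-z_3^2)=0 . \]
It has three distinct real roots, because $(1+7z_0^2)^3>27z_0^2$. The antipodal map exchanges the outer roots. So the middle root gives $\Sigma_1'\cong(S^1\times S^1)/\pm1$, and the largest root gives $\Sigma_2'\cong S^1\times S^1$. Setting $z_4=0$ gives one homologically non-trivial circle in $\Sigma'_1$ and two in $\Sigma_2'$. Their $z$-coordinates for general $a$ are read off from \eqref{eq:affine}.

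The form $dz/(z_2z_3)$ is real and non-zero along the circles, so $\alpha$ has no zeros there and has non-zero periods. On $\Sigma_2'$ the map $A$ is a translation exchanging the two circles. Since $A^*\alpha=\alpha$, their periods agree when they are oriented homologously.

The map $j_1$ reverses the orientation of $\Sigma_j'$ and fixes the circles. So there is a unique $j_1$-invariant harmonic form on $\Sigma'_j$ with the prescribed period. Uniqueness gives the symmetries. A non-zero harmonic 1-form on a torus has no zeros, and $j_1$-invariance makes its normal component vanish along the circles.
\end{proof}

\begin{lemma}\label{lem:dist}
Let $d_j$ be the distance from $p$ to $\Gamma_j$ within $\Sigma$. If $a$ is small, then $d_2<d_1$.
\end{lemma}

\begin{proof}
For a projective smoothing of a Calabi--Yau variety with trivial relative canonical bundle, the polarised Ricci-flat metrics converge smoothly on compact subsets of the regular part of the central fibre \cite[Theorem~1.4]{RZ}. We apply this to $X_a$ as $a\to0$. It shows that any path in $\Sigma$ from $\{|z|=4\}$ to $\{|z|=1\}$ has length at least $c$, independently of $a$.

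For $4<K<1/a$, the set $C_K=\Sigma\cap\{|z|=K\}$ consists of four circles. Each meets $\Gamma_2$ at $z=K$. The area of $\Sigma$ is independent of $a$, and the Cauchy--Schwarz inequality gives
\[ \int_4^{1/a}\operatorname{length}(C_K)^2\,\frac{dK}K\le8\pi\operatorname{area}(\Sigma). \]
So for small $a$ some $C_K$ has length less than $c$. A path from $p$ to $\Gamma_1$ meets $C_K$ and afterwards crosses $\{1\le|z|\le4\}$. Hence $d_2<\operatorname{dist}(p,C_K)+c\le d_1$.
\end{proof}

We fix such an $a$.

\subsection{A harmonic 1-form with poles}

Let $\mathbb T^3=(\R/\ell\Z)^3$, and give $\mathbb T^3\times X$ the $\Gt$-structure $dx_{123}-\sum dx_i\wedge\omega_i$. For $k=1,2,3$, let $\iota_k$ act as $j_k$ on $X$ and change the sign of $x_i$ for $i\ne k$. Let $\tau_k$ translate $x_k$ by $\ell/2$, and let $\iota_0=(-1,\mathrm{id}_X)$. Together with $A$ and $B$ these maps generate a finite group $\hat G$, in which $\iota_1$ and $\iota_2$ are central. The $\Gt$-structure is equivariant, and $\iota_0$ reverses the orientation.

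Let $L_0$ be the disjoint union of $\Fix(\iota_1)$ and $\Fix(\iota_3)$. It consists of four copies each of $S^1\times\Sigma$ and $S^1\times\Sigma'$. Both fixed loci contain the closed geodesics $\{x\}\times\Gamma_j$ for $x\in\{0,\ell/2\}^3$. We regard $\alpha$ as a harmonic form on $L_0$.

For $j=1,2$ let $u_j$ be the function on $L_0$, with mean zero on each component, that solves
\[ \Delta u_j=\pm\sum_{x\in\{0,\ell/2\}^3}(-1)^{2(x_1+x_3)/\ell}\,\delta_{\{x\}\times\Gamma_j}. \]
The sign is $+$ on $\Fix(\iota_1)$ and $-$ on $\Fix(\iota_3)$. The right-hand side has integral zero on each component. Put $\eta_j=du_j$. The symmetries are as follows:
\begin{equation}\label{eq:symmetries}
\begin{array}{c|ccc}
&\iota_0,\iota_1,\iota_2,A,\tau_2&B&\tau_1,\tau_3\\\hline
\alpha&+&-&+\\
\eta_j&+&+&-
\end{array}
\end{equation}
If $r$ is the distance to a closed geodesic, then $\Delta\log r$ is bounded near that geodesic, away from it. So near each of its poles $u_j$ equals $\pm\frac1{2\pi}\log r$ plus a $C^1$-function.

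\begin{proposition}\label{prop:limitform}
There are $\ell,c_*,\varepsilon>0$ such that, away from its poles, the form
\[ \lambda_0=\alpha+\varepsilon(\eta_2-c_*\eta_1) \]
vanishes exactly on $Z_0=\{0,\ell/2\}^3\times\{p,\bar p\}$. Near each point of $Z_0$ we have $|\lambda_0|\asymp\operatorname{dist}(\cdot,Z_0)^3$. At each such point the index of $\lambda_0$ is $\pm3$, and $\nabla\eta_1\ne0$.
\end{proposition}

\begin{proof}
Let $H_\tau$ be the heat kernel of $\Sigma$, and put
\[ G_j(k)=\big((\Delta_\Sigma+k^2)^{-1}\delta_{\Gamma_j}\big)(p)=\int_0^\infty e^{-k^2\tau}\int_{\Gamma_j}H_\tau(p,\cdot)\,d\tau>0 . \]
Varadhan's formula \cite{Var} states that $-4\tau\log H_\tau\to\operatorname{dist}^2$ uniformly as $\tau\to0$. It implies $G_j(k)=e^{-(d_j+o(1))k}$ as $k\to\infty$.

Put $k=2\pi/\ell$ and $\theta=kx_1$. On a component $S^1\times\Sigma$ with $x_3=0$, Fourier expansion gives
\[ u_j(x_1,p)=\frac4\ell\sum_nG_j(nk)\cos n\theta . \]
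Here and below $n$ runs over the odd positive integers. In particular, $\partial_{x_1}^2u_1\ne0$ on $Z_0$. Set
\[ c_*=\frac{\sum n^2G_2(nk)}{\sum n^2G_1(nk)},\qquad A_n=G_2(nk)-c_*G_1(nk),\qquad\eta=\eta_2-c_*\eta_1 . \]
As $k\to\infty$ we have, uniformly in $n$,
\[ c_*=e^{(d_1-d_2+o(1))k},\qquad G_2(nk)/G_1(nk)=e^{(d_1-d_2+o(1))nk}. \]
By Lemma~\ref{lem:dist} we can fix $\ell$ so small that $A_n>0$ for all $n\ge3$. Since $\sum n^2A_n=0$, along $S^1\times\{p\}$ we have
\[ \eta(\partial_{x_1})=\frac{4k}\ell\sum_{n\ge3}nA_n\,(n\sin\theta-\sin n\theta). \]
Each bracket has the sign of $\sin\theta$ and vanishes to order exactly three at $\theta=0$ and $\theta=\pi$. So the same holds for $\eta(\partial_{x_1})$.

Take normal coordinates $(x,w)\in\R\times\mathbb C$ at a point of $Z_0$, and put $\varrho=|(x,w)|$. The harmonic function $u_2-c_*u_1$ is invariant under $x\mapsto-x$ and $w\mapsto iw$. So it is even, and its Hessian is a multiple of $\operatorname{diag}(2,-1,-1)$. This multiple is zero by the choice of $c_*$. Thus, for some $c'\ne0$,
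\[ |\eta|\le C\varrho^3,\qquad\eta(\partial_x)=c'x^3+O(|w|\varrho^2+\varrho^4),\qquad|\alpha|\asymp|w|^3,\qquad\alpha(\partial_x)=0 . \]
Fix a small $c_1>0$ and a small ball. On $\{|w|\le c_1\varrho\}$, the component $\lambda_0(\partial_x)$ has the sign of $c'x$ and size at least $c\varepsilon\varrho^3$. On $\{|w|\ge c_1\varrho\}$ we have $|\varepsilon\eta|\le\frac12|\alpha|$ once $\varepsilon$ is small. So $|\lambda_0|\asymp\varrho^3$. Moreover, the linear homotopy from $\lambda_0$ to $c'x^3dx+\alpha$ has no further zeros, so the index is $\pm3$.

Outside these balls, $\lambda_0(\partial_{x_1})=\varepsilon\eta(\partial_{x_1})$ is non-zero on a fixed neighbourhood of the zero set of $\alpha$. Near a pole, the component of $\eta$ along the geodesic is bounded, while that of $\alpha$ is bounded away from zero. Everywhere else $\eta$ is bounded and $|\alpha|\ge c$. So for small $\varepsilon$ there are no other zeros.
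\end{proof}

\subsection{Turning the 1-form into gluing data}

The tuple $(\mathbb T^3\times X,\iota_2,\hat G,dx_2)$ is a set of gluing data with $Z=\emptyset$. Let $M_\delta$ be the resulting smooth compact $\Gt$-manifold with parameter $t=\delta$. The group $\hat G$ acts on it equivariantly. Let $L_\delta\subset M_\delta$ be the fixed locus of $\iota_1$.

In the exterior chart, $L_\delta$ is $L_0/\iota_2$ with the tubes of radius $\delta$ about the geodesics $\{x\}\times\Gamma_j$ removed. We call the components of this set the \emph{pieces}. The geodesics form the fixed locus of $\iota_1$ in $\Fix(\iota_2)$. Along them the normal bundle of $\Fix(\iota_2)$ splits into the eigenspaces $E_+\oplus E_-$ of $\iota_1$. These are tangent to $\Fix(\iota_1)$ and $\Fix(\iota_3)$, and have parallel trivialisations.

By \eqref{eq:lift}, $\iota_1$ acts on the Eguchi--Hanson fibres by $[y_1,y_2]\mapsto[\iota_1y_1,-\iota_1y_2]$. Its fixed points are the pairs $\pm(y,y')\in E_+\times E_-$ with $\mu(y,y')=\delta^2dx_2$. Here $y\neq0$ determines $y'$, and $|y||y'|=\delta^2$. So for each geodesic a neck $S^1\times(\mathbb C^*/\pm1)$ joins the two adjacent pieces, and $r=\max\{|y|,|y'|\}$ on it. Let $\theta$ be the arc length along the geodesic. By Proposition~\ref{prop:preglue} and Theorem~\ref{thm:perturb}, the metric on the neck is
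\begin{equation}\label{eq:neck}
\hat g+O(r^2+\delta^{2/5}),\qquad\hat g=d\theta^2+(1+\delta^4|y|^{-4})|dy|^2,
\end{equation}
with corresponding bounds on derivatives at scale $r$. Away from the geodesics, the metric converges smoothly to that of $L_0/\iota_2$.

\begin{lemma}\label{lem:necks}
Let $\gamma$ be one of $\alpha,\eta_1,\eta_2$. There are harmonic 1-forms $\gamma^\delta$ on $L_\delta$, with the symmetries \eqref{eq:symmetries}, which converge smoothly to $\gamma$ away from the geodesics as $\delta\to0$. On a neck at which $\gamma$ has polar part $q\,d\log|y|$,
\[ r\,\big|\gamma^\delta-q\,d\log|y|\big|\to0\qquad\text{as }(\delta,r)\to(0,0). \]
\end{lemma}

\begin{proof}
On both sides of a neck we can write $\gamma=q\,d\log|y|+q'd\theta+dh$, with $h$ of class $C^1$ and of mean zero on the geodesic. The constants $q,q'$ are the same on both sides, by the signs in the definition of $u_j$ and by Lemma~\ref{lem:real}. Cutting off $h$ at a fixed small radius gives a closed form $\tilde\gamma$ on $L_\delta$ with the same symmetries. Let $\gamma^\delta=\tilde\gamma+df_\delta$ be its harmonic representative, where $f_\delta$ has mean zero on each component of $L_\delta$.

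We first bound $f_\delta$. The form $q\,d\log|y|+q'd\theta$ is coclosed for $\hat g$. By \eqref{eq:neck},
\[ \Delta f_\delta=d^*F_1+F_0,\qquad|F_1|\le C(1+\delta^{2/5}r^{-1}),\quad|F_0|\le C . \]
In particular, $F_1$ is bounded in $L^{10/3}$. Functions on a piece extend over the removed tubes by the inversion $y\mapsto\delta^2/\bar y$ and a fixed cut-off, with a uniform bound in $H^1$. So the Sobolev and Poincar\'e inequalities hold uniformly on the pieces. Each piece is preserved by one of $B,\tau_1,\tau_3$ under which $f_\delta$ is odd. Hence $f_\delta$ has mean zero on each piece, and the energy estimate bounds it in $H^1$. Since $10/3>3$, Moser iteration gives $\sup|f_\delta|\le C$.

Away from the geodesics, any subsequential limit of $\gamma^\delta$ differs from $\gamma$ by the differential of a bounded harmonic function. Such a function extends over the geodesics and is locally constant. This proves the convergence.

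For the last claim, take points on a neck with $(\delta,r)\to(0,0)$, and rescale by $r^{-1}$. A subsequence of $f_\delta$ converges in $C^1_{\mathrm{loc}}$ to a bounded harmonic function $f$ on $\R\times(\mathbb C^*/\pm1)$, where the metric is either flat or of the form $\hat g$. It suffices to show that $f$ is constant.

In the flat case $f$ lifts and extends to $\R^3$, and Liouville's theorem applies. In the other case the geometry is bounded, so $\partial_\theta f$ is bounded and harmonic. Suppose that its supremum is positive. Passing to a pointed limit along a maximising sequence, the strong maximum principle gives a bounded function with constant positive $\theta$-derivative, which is impossible. The same applies to $-f$. So $f$ is a bounded harmonic function on $\mathbb C^*$, hence constant.
\end{proof}

Let $G<\hat G$ be generated by $\iota_0,\iota_1,\iota_2,A,\tau_2,B\tau_1$ and $B\tau_3$. By \eqref{eq:symmetries}, the forms $\alpha^\delta$, $\eta_1^\delta$ and $\eta_2^\delta$ transform under $G$ by one and the same character $\kappa$.

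\begin{proposition}\label{prop:example}
For small $\delta$ there is a number $c_\delta$ such that $(M_\delta,\iota_1,G,\lambda)$, with
\[ \lambda=\alpha^\delta+\varepsilon(\eta_2^\delta-c_\delta\eta_1^\delta), \]
is a set of gluing data. The form $\lambda$ has eight zeros, each of index $\pm3$, and the resulting manifold $N^\circ$ is simply connected.
\end{proposition}

\begin{proof}
The involution $\iota_2$ exchanges $(x,p)$ and $(x,\bar p)$ for $x\in\{0,\ell/2\}^3$. So $Z=Z_0/\iota_2$ has eight points, and $B\tau_1,\tau_2,B\tau_3$ permute them transitively. Each point is fixed by $\iota_0$ and $A$, and $\iota_0A^2$ acts as $-1$ on its tangent space. This is condition~\ref{d:minus} of Definition~\ref{def:data}.

A harmonic germ on $L_\delta$ at a point of $Z$ which is invariant under $\iota_0$ and $A$ is even, and its Hessian lies in the line spanned by $\operatorname{diag}(2,-1,-1)$. For small $\delta$, the tensor $\nabla\eta_1^\delta$ spans this line, by Proposition~\ref{prop:limitform} and Lemma~\ref{lem:necks}. This is condition~\ref{d:trans}. It also shows that a unique $c_\delta$ makes $\nabla\lambda$ vanish on $Z$, and that $c_\delta\to c_*$.

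By evenness, the whole 2-jet of $\lambda$ then vanishes on $Z$. Smooth convergence gives $|\lambda-\lambda_0|\le o(1)\operatorname{dist}(\cdot,Z)^3$ on a fixed neighbourhood of $Z$. This proves condition~\ref{d:order}, and shows that the indices are $\pm3$.

On every neck, the coefficient of $d\log|y|$ in $\lambda_0$ is $\pm\varepsilon/2\pi$ or $\pm\varepsilon c_*/2\pi$, and $|d\log|y||\asymp r^{-1}$. By Lemma~\ref{lem:necks} there is a fixed $r_0>0$ such that $\lambda$ has no zeros on $\{r\le r_0\}$ for small $\delta$. On the remaining compact set, $\lambda$ converges uniformly to the nowhere vanishing form $\lambda_0$. So the zero set of $\lambda$ is $Z$.

Finally, we apply the description of the fundamental group in Proposition~\ref{prop:shape} twice. The lifts of $\iota_2$ to $\R^3\times X$ that have fixed points generate $\iota_2$ and the lattice translations in $x_1$ and $x_3$. So $\pi_1(M_\delta)=\Z$, generated by the $x_2$-circle. In the second step, $\Pi$ is the infinite dihedral group generated by the lifts of $\iota_1$ covering $x_2\mapsto-x_2$ and $x_2\mapsto\ell-x_2$. Both have fixed points, so $\pi_1(N^\circ)=1$.
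\end{proof}

Applying Theorem~\ref{thm:A} to these gluing data proves Theorem~\ref{thm:B}.

\end{document}
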